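\documentclass[aps,floats]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\B{\mathcal B}
\def\En{\mathcal E}
\def\Var{\operatorname{Var}}
\def\len{\operatorname{len}}
\def\pf{\noindent{\it Proof.} }
\def\eop{\hfill$\square$\medskip}

\begin{document}

\title{Localization length and sublinear variance of renormalized hoppings\\
for Anderson localization models in dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exact decimation of the Anderson tight-binding model at fixed energy produces a renormalized hopping $V$ between two sites at distance $n$. Monthus and Garel [arXiv:0905.4127] found numerically that, in the localized phase in $d=2,3$, the fluctuations of $\ln|V|$ are smaller than the order $n^{1/2}$ of the one-dimensional log-normal law. We prove this in every dimension $d\ge2$. Our only hypothesis is the exponential decay of a fractional moment of the Green function, which holds at all energies for strong disorder. We show that the average of $-\ln|V|$ is asymptotic to a deterministic norm, which defines a localization length in each direction. We then show that $\Var(\ln|V|)\le Cn/(\ln n)^{\kappa}$ with $\kappa=1/(10d+30)$. Results of this type were known below the spectrum, where all paths have positive weights. Inside the spectrum, we control interferences and resonances by showing that $-\ln|V|$ equals, up to an error $n^{1/3+3\delta}$ with $\delta$ small, the ground-state energy of a polymer with local random energies on all scales.
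\end{abstract}

\maketitle

\section{Introduction}

In a disordered insulator, the amplitude to tunnel between two distant points is exponentially small and varies enormously between samples, so that the natural observable is its logarithm. In one dimension this logarithm obeys a central limit theorem, with a mean and a variance that are both proportional to the distance \cite{ATAF}. In higher dimension many paths compete. Nguyen, Spivak and Shklovskii \cite{NSS} and Medina and Kardar \cite{MK} described this competition by sums over directed paths, which lead to the statistics of the directed polymer in a random medium. Monthus and Garel \cite{MG} tested this picture on the hoppings generated by the exact renormalization (RG) procedure of Aoki \cite{Aoki}. Their data follow
\begin{equation}
\ln|V|\simeq-\frac{n}{\xi_{loc}}+n^{\omega}u ,
\label{conj}
\end{equation}
where $n$ is the distance and $u$ is random of order one, with $\omega\simeq0.33$ in $d=2$ and $\omega\simeq0.24$ in $d=3$. In $d=2$ the same behavior has been observed for conductances \cite{Somoza,Lemarie}, and more recently for wave packets, eigenstates and Green functions \cite{Mu,Izem}.

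The closest rigorous results concern energies {\it below the spectrum}. The Green function is then a sum of path weights of one sign, and its logarithm defines a random metric. In that setting Zerner \cite{Zerner} proved the existence of the decay rate. Sodin \cite{Sodin} obtained, for suitable potentials, the variance bound $n/\ln n$ that Benjamini, Kalai and Schramm \cite{BKS} had found for first-passage percolation. Inside the spectrum, paths interfere and the Green function has poles, so these arguments do not apply. There one has exponential upper bounds \cite{FS,AM,ASFH}, Lyapunov exponents on trees \cite{AW}, and lower bounds on the variance on strips \cite{BGV}. To our knowledge, neither the existence of $\xi_{loc}$ in Eq.~\ref{conj} nor even a variance bound of order $n$ has been proved inside the spectrum for $d\geq2$.

Our purpose is to obtain such results for the Anderson model itself, without any forward-scattering approximation. For $d\ge2$, under the usual fractional-moment condition of localization, we prove that:

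(i) the leading term of Eq.~\ref{conj} is correct, with a non-random localization length in each direction;

(ii) the variance of $\ln|V|$ is at most $Cn/(\ln n)^\kappa$, so that the one-dimensional form with a random term $n^{1/2}u$ is impossible.

We do not obtain the value of $\omega$. Even for first-passage percolation on $\Z^d$ with independent positive weights, a variance bound $n^{1-c}$ is open, although it has been proved for rotationally invariant models \cite{BSS,ABR}.

Section \ref{secmodel} defines the model and states the theorem. Section \ref{secdist} shows that the logarithm of the Green function behaves as a random distance. Section \ref{secpol} turns this distance into a polymer ground-state energy. The variance and the mean are studied in Section \ref{secstat}, and Section \ref{secconc} concludes.

\section{Renormalized hoppings at fixed energy}
\label{secmodel}

\subsection{Anderson tight-binding model}

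The sample is the torus $\T=(\Z/L\Z)^d$ with $d\ge2$. We write $|x-y|$ for the distance in the maximum norm, $Q(x,\rho)$ for the box $\{y:|x-y|\le\rho\}$, and $x\sim y$ for nearest neighbors. The Hamiltonian is
\begin{equation}
(H\psi)(x)=\epsilon_x\psi(x)+\sum_{y\sim x}\psi(y),
\end{equation}
where the $\epsilon_x$ are independent and uniform on $[-W/2,W/2]$. We fix a real energy $E$. For a finite set $\Lambda$ of sites of $\T$ or $\Z^d$, let $H_\Lambda$ be the restriction of $H$ and set
\begin{equation}
G_\Lambda=(E-H_\Lambda)^{-1},\qquad T_\Lambda(x,y)=-\ln|G_\Lambda(x,y)| .
\end{equation}
The index is dropped for $\Lambda=\T$. If $x$ and $y$ are connected in $\Lambda$, the rational function $G_\Lambda(x,y)$ of the on-site energies is not identically zero, as one sees by sending to infinity the energies outside a shortest path. Hence $T_\Lambda(x,y)$ is almost surely finite.

\subsection{Renormalized parameters}

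The RG rules of \cite{Aoki,MG} are the steps of Gaussian elimination in $E-H$, so their outcome is a Schur complement. We take a set $S$ of at most $2^d$ surviving sites, at mutual distances at least $3$. The renormalized hoppings and on-site energies are then
\begin{equation}
V_{xy}=\sum_{u\sim x,\ v\sim y}G_{\T\setminus S}(u,v),\qquad
\epsilon^R_x=\epsilon_x+\sum_{u,v\sim x}G_{\T\setminus S}(u,v).
\label{defV}
\end{equation}
The geometry of \cite{MG} is $S=\{0,L/2\}^d$.

\subsection{Localized phase}

We assume that there are $s\in(0,1)$, $m>0$ and $C_0<\infty$ such that, for every box $Q\subset\Z^d$ of center $x$ and every $y\in Q$,
\begin{equation}
\E\,|G_Q(x,y)|^s\le C_0\,e^{-sm|x-y|}.
\label{loc}
\end{equation}
This is the condition of Aizenman and Molchanov \cite{AM}; see \cite{ASFH} for finite-volume criteria.

It holds for every $E$ when $W>32d^2$, by the following standard argument. For $x\neq y$ one has $G_\Lambda(x,y)=G_\Lambda(x,x)\sum_{u\sim x}G_{\Lambda\setminus x}(u,y)$. The average of $|G_\Lambda(x,x)|^{1/2}$ over $\epsilon_x$ is at most $c=\sqrt{8/W}$. By iteration, $\E|G_\Lambda(x,y)|^{1/2}\le\sum_{k\ge|x-y|}(2d)^kc^{k+1}$, and $2dc<1$.

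In $d=2$, pure point spectrum at every $W>0$ has recently been announced \cite{OpenAI}. We do not use that work, and we have not checked whether its estimates give Eq.~\ref{loc}.

\subsection{Main result}

\begin{theorem}
\label{main}
Let $d\ge2$ and assume Eq.~\ref{loc}. There is a norm $\mu$ on $\mathbb R^d$, invariant under the lattice symmetries, such that for distinct $x,y\in S$ at distance $n=|x-y|$
\begin{eqnarray}
\E\ln|V_{xy}|&=&-\min_{k\in\Z^d}\mu(y-x+Lk)+o(n),
\label{mean}\\
\Var\big(\ln|V_{xy}|\big)&\le&\frac{C\,n}{(\ln n)^{\kappa}},\qquad \kappa=\frac1{10d+30}.
\label{var}
\end{eqnarray}
Both estimates are uniform in $L$, $S$, $x$ and $y$. They also hold with $G(x,y)$ in place of $V_{xy}$.
\end{theorem}

\subsection{Conventions}

Constants $C$ may depend on $d$, $W$, $E$, on the constants of Eq.~\ref{loc}, and on the order $q$ of the norm $\|X\|_q=(\E|X|^q)^{1/q}$. We fix a small $\delta>0$, depending only on $d$, and put $p=30d/\delta$. In exponents, $O(\delta)$ means at most $\delta$ times a constant depending only on $d$.

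We write $X\lesssim Y$ if $\|(X-Y)_+\|_q\le C$ for every finite $q$, and $X\approx Y$ if also $Y\lesssim X$. An event is {\it negligible at scale} $\ell$ if its probability is $O(\ell^{-q})$ for every $q$. Two elementary facts will be used repeatedly.

(a) If $X\lesssim Y$ uniformly over a family of size at most $\ell^C$, then outside a negligible event $X\le Y+\ell^\delta$ for the whole family. This follows from the Markov inequality.

(b) If $\|X\|_{2q}\le C\ell^C$, then a negligible event contributes at most $C$ to $\|X\|_q$. This follows from the Cauchy--Schwarz inequality.

\section{Logarithm of the Green function as a random distance}
\label{secdist}

\subsection{Triangle inequality}

The first lemma does not use localization. It relies on one-site averaging, as do related estimates on trees \cite{AW} and the bounds on averaged logarithms of the Green function in \cite{BO}.

\begin{lemma}
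\label{tri}
Uniformly in $\Lambda$, for $x,y,z$ in one connected component of $\Lambda$:

(i) $T_\Lambda(x,y)\lesssim T_\Lambda(x,z)+T_\Lambda(z,y)$;

(ii) $0\lesssim T_\Lambda(x,y)$ and $T_\Lambda(x,x)\approx0$;

(iii) $T_\Lambda(x,y)\lesssim T_{\Lambda\setminus z}(x,y)$ if $z\ne x,y$;

(iv) $\|T_\Lambda(x,y)\|_q\le C(1+k)$ if $x$ and $y$ are joined by a path of $k$ steps in $\Lambda$.
\end{lemma}

\pf (i) Fix all energies except $\epsilon_z$. By Cramer's rule, $G_\Lambda(x,y)$ is a ratio of two affine functions of $\epsilon_z$. Its derivative is $G_\Lambda(x,z)G_\Lambda(z,y)$. Therefore
\begin{equation}
\frac{G_\Lambda(x,z)G_\Lambda(z,y)}{G_\Lambda(x,y)}=\frac1{\epsilon_z-a}-\frac1{\epsilon_z-b},
\end{equation}
where $a,b$ do not depend on $\epsilon_z$, and the first term is absent if the numerator is constant. The modulus of this ratio exceeds $t$ with probability at most $8/(Wt)$.

(ii) The Schur formula reads
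\begin{equation}
1/G_\Lambda(x,x)=E-\epsilon_x-\sum_{u,v\sim x}G_{\Lambda\setminus x}(u,v).
\label{schur}
\end{equation}
Averaging over $\epsilon_x$ gives $0\lesssim T_\Lambda(x,x)$. By (i), $T_\Lambda(x,x)\lesssim2T_\Lambda(x,y)$, so $0\lesssim T_\Lambda(x,y)$. Applying this bound in $\Lambda\setminus x$ to the right side of Eq.~\ref{schur} gives $T_\Lambda(x,x)\lesssim0$.

(iii) Use (i) and (ii) in $G_{\Lambda\setminus z}(x,y)=G_\Lambda(x,y)-G_\Lambda(x,z)G_\Lambda(z,y)/G_\Lambda(z,z)$.

(iv) For $x\sim y$, delete all other neighbors of $x$ and $y$ by (iii). The isolated pair has Green function $1/[(E-\epsilon_x)(E-\epsilon_y)-1]$, whose modulus is bounded below. Thus $T_\Lambda(x,y)\lesssim0$. Now apply (i) along the path, and bound the negative part by (ii). \eop

\subsection{Relation with the renormalized hoppings}

\begin{lemma}
\label{VG}
One has $-\ln|V_{xy}|\approx T(x,y)$.
\end{lemma}

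\pf Delete the sites $z\in S\setminus\{x,y\}$ one at a time. At each step, with $\Lambda'=\Lambda\setminus z$,
\begin{equation}
G_\Lambda(x,y)=G_{\Lambda'}(x,y)+G_\Lambda(z,z)\sum_{u,v\sim z}G_{\Lambda'}(x,u)G_{\Lambda'}(v,y).
\end{equation}
Since $d\ge2$, any two neighbors $u,v$ of $z$ are joined by at most four steps in $Q(z,1)\setminus z\subset\Lambda'$. Hence $\Lambda'$ is connected, and Lemma \ref{tri} gives $T_{\Lambda'}(x,y)\lesssim T_{\Lambda'}(x,u)+T_{\Lambda'}(v,y)$. The identity above then yields $T_{\Lambda'}(x,y)\lesssim T_\Lambda(x,y)$. The converse is Lemma \ref{tri}(iii).

In the final domain $\Lambda$ one has $G_\Lambda(x,y)=G_\Lambda(x,x)\,V_{xy}\,G_{\Lambda\setminus x}(y,y)$, and Lemma \ref{tri}(ii) concludes. \eop

It is therefore enough to study $T(x,y)$.

\subsection{Locality}

\begin{lemma}
\label{local}
Let $\ell\geq1$, $\rho=\ell^{1+2\delta}\le L/4$ and $|x-y|\le\ell$. Then $m|x-y|\lesssim T_{Q(x,\rho)}(x,y)\approx T(x,y)$.
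\end{lemma}

\pf Put $Q=Q(x,\rho)$. Eq.~\ref{loc} and the Markov inequality give $m|x-u|\lesssim T_Q(x,u)$ for all $u\in Q$. The resolvent identity reads
\begin{equation}
G(x,y)-G_Q(x,y)=\sum_{u\in Q,\ u'\notin Q,\ u\sim u'}G_Q(x,u)G(u',y).
\end{equation}
Let $\ell$ be large. Outside a negligible event, the right side has modulus at most $e^{-m\rho/2}$, whereas $|G_Q(x,y)|\ge e^{-\ell^\delta(1+\ell)}$ by Lemma \ref{tri}(iv). The two logarithms then differ by at most $1$. The negligible event, and the case of bounded $\ell$, are covered by Lemma \ref{tri}(iv). \eop

\subsection{RG rule for one change of scale}

An {\it $\ell$-chain} from $x$ to $y$ is a sequence $z_0=x,z_1,\dots,z_k=y$ such that
\begin{equation}
1\le k\le\ell^{1/2+2\delta},\qquad |z_a-z_{a+1}|\le\ell,\qquad |z_a-z_b|>\ell\ \text{ if }|a-b|\ge2 .
\label{chain}
\end{equation}
A set of diameter at most $\ell$ contains at most two vertices of a chain. Two consecutive steps have total length more than $\ell$. For large $\ell$ and $|x-y|\le\ell^{3/2}$, chains exist: take a shortest sequence with steps of length at most $\ell$.

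\begin{lemma}
\label{rg}
Let $\ell$ be large, $\ell^{1+2\delta}\le L/4$ and $|x-y|\le\ell^{3/2}$. Put $\lambda=\ell^\delta$ and $k_0=1+C\lambda|x-y|/\ell$. Outside a negligible event, there is an $\ell$-chain from $x$ to $y$ with at most $k_0$ steps and
\begin{equation}
\sum_aT(z_a,z_{a+1})\le T(x,y)+5\lambda k_0 .
\label{geod}
\end{equation}
Moreover, with the minimum taken over all $\ell$-chains from $x$ to $y$,
\begin{equation}
\Big\|\,T(x,y)-\min\sum_aT_{Q(z_a,\ell^{1+2\delta})}(z_a,z_{a+1})\Big\|_p\le C\ell^{1/2+3\delta}.
\label{minplus}
\end{equation}
\end{lemma}

\pf Outside a negligible event, all $u,v,w\in Q(x,\ell^2)$ satisfy
\begin{equation}
T(u,w)\le T(u,v)+T(v,w)+\lambda,\qquad -\lambda\le T(u,v)\le\lambda(1+|u-v|).
\label{good}
\end{equation}
For $|u-v|\le\ell$ we may also assume that $T(u,v)\ge m|u-v|-\lambda$, and that $T(u,v)$ is within $\lambda$ of its local version of Lemma \ref{local}.

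Suppose $|z-y|>\ell$, and let $\chi$ be the indicator of $Q=Q(z,\lfloor\ell\rfloor-1)$. The identity $\chi G-G\chi=G(\chi H-H\chi)G$ gives
\begin{equation}
G(z,y)=\sum_{u\in Q,\ u'\notin Q,\ u\sim u'}\big[G(z,u)G(u',y)-G(z,u')G(u,y)\big].
\end{equation}
There are fewer than $e^\lambda$ products, so one of them has modulus at least $e^{-\lambda}|G(z,y)|$. Replacing $u$ by its neighbor $u'$ costs at most $3\lambda$ by Eq.~\ref{good}. We obtain a site $z'$ with $|z-z'|=\lfloor\ell\rfloor$ and
\begin{equation}
T(z,z')+T(z',y)\le T(z,y)+4\lambda .
\end{equation}

Iterate this step from $z=x$ until the distance to $y$ is at most $\ell$, and then step to $y$. Each iteration lowers $T(\cdot,y)$ by at least $m\ell/2$. By Eq.~\ref{good} there are at most $k_0\le\ell^{1/2+2\delta}$ steps, and the sequence stays well inside $Q(x,\ell^2)$. Next extract a subsequence, by jumping from each retained vertex to the last vertex within distance $\ell$ of it. The result is a chain, and each erased vertex costs at most $\lambda$. This proves Eq.~\ref{geod}.

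Conversely, Eq.~\ref{good} gives $T(x,y)\le\sum_aT(z_a,z_{a+1})+\lambda k$ for every chain with $k$ steps. Passing to the local versions costs $\lambda$ per step. This proves Eq.~\ref{minplus}, since the negligible event contributes at most $C$. \eop

The error in Eq.~\ref{minplus} is about the cube root of the new scale $\ell^{3/2}$, and so is small compared with its square root. Minima over chains with small errors are also the starting point of \cite{BSS,ABR}. There the passage time is exactly a minimum over paths of positive weights. Here it is not, and the errors must be retained at every scale.

\section{Polymer with random energies on all scales}
\label{secpol}

\subsection{Scales, links and trees}

Fix $x,y$ with $n=|x-y|$ large. Define
\begin{equation}
\ell_j=n^{(2/3)^{J-j}},\qquad \rho_j=\ell_j^{1+2\delta},\qquad r_j=\ell_j^{1/3+4\delta}\qquad(0\le j\le J),
\end{equation}
where $J$ is the largest integer for which $\ell_0\ge(\ln n)^{1/(2d+6)}$. Then $\ell_{j+1}=\ell_j^{3/2}$, $\ell_J=n$ and
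\begin{equation}
(\ln n)^{1/2}\le\ell_0^{\,d+3}\le(\ln n)^{3/4}.
\label{l0}
\end{equation}
In particular, all scales are large when $n$ is large.

A {\it $j$-link} is a pair $e=(u,v)$, labeled by its level $j$, with $|e|=|u-v|\le\ell_j$. Its {\it support} is $Q(u,\rho_j)$. If $\rho_j>L/4$, which can happen only for $j=J$, we take the support to be $\T$, which is then contained in $Q(u,2\rho_j)$. Let $\tau(e)$ be $T_\Lambda(u,v)$ with $\Lambda$ the support. By Lemma \ref{local}, $\tau(e)\approx T(e)$.

A {\it tree} rooted at a $0$-link is that link alone. A tree rooted at a $(j+1)$-link $e=(u,v)$ consists of $e$, of an $\ell_j$-chain from $u$ to $v$ whose steps are regarded as $j$-links, and of a tree rooted at each of these children. The support of a child is contained in that of its parent, because $\ell_j^{3/2+2\delta}+\rho_j\le\rho_{j+1}$. The trees with a given root form a finite non-random set. They are the configurations of the polymer.

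Given link energies $R(e)$, the energy of a tree and the ground-state energy are
\begin{equation}
\En(\gamma)=\sum_{f\in\gamma}R(f),\qquad \sigma(e)=\min_{\gamma\text{ rooted at }e}\En(\gamma).
\end{equation}
Links are always counted with multiplicity. For a link of level at least $1$,
\begin{equation}
\sigma(e)=R(e)+\min_{\text{chains for }e}\ \sum_a\sigma(e_a).
\label{dp}
\end{equation}

We also fix nested partitions $\B_0,\dots,\B_J$ of $\T$ into rectangular {\it blocks}, with sides in $[\lceil\ell_j/3\rceil,2\lceil\ell_j/3\rceil)$ at level $j$. A box of radius $4\rho_j$ meets at most $\frac12\ell_j^{3d\delta}$ blocks of $\B_j$. It therefore contains at most $\ell_j^{3d\delta}$ vertices of any $\ell_j$-chain.

\subsection{Rare defects do not accumulate}

The following lemma replaces the usual counting of bad boxes in multiscale analysis \cite{FS}.

\begin{lemma}
\label{sparse}
Let $j<J$. For each $j$-link $f$, let $Z(f)\ge0$ depend only on the on-site energies in its support. Assume $\|Z(f)\|_p\le\zeta$ and $\P(Z(f)>0)\le\ell_j^{-8d}$. Then, for every $(j+1)$-link $e$,
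\begin{equation}
\Big\|\max_{\text{\rm chains for }e}\ \sum_aZ(e_a)\Big\|_p\le\zeta\,\ell_j^{4d\delta}.
\end{equation}
\end{lemma}

\pf Let $Z_B$ be the maximum of $Z$ over the links starting in $B\in\B_j$. The sum along any chain is at most $2\sum_BZ_B$, where $B$ runs over the blocks that a chain for $e$ can reach. At most $\ell_j^{4d}$ links start in these blocks, and $\E Z(f)\le\zeta\ell_j^{-4d}$ by Cauchy--Schwarz. Thus $\sum\E Z_B\le\zeta$ and $\sum\E Z_B^p\le\ell_j^{4d}\zeta^p$.

A greedy coloring splits the blocks into at most $\ell_j^{3d\delta}$ families, such that blocks in one family are more than $2\rho_j$ apart. Within a family the $Z_B$ are independent. Rosenthal's inequality \cite{Rosenthal} states that $\|\sum X_i\|_p\le C[\sum\E X_i+(\sum\E X_i^p)^{1/p}]$ for independent $X_i\ge0$. Each family therefore contributes at most $C\zeta\ell_j^{4d/p}\le C\zeta\ell_j^{\delta/2}$. \eop

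\subsection{Construction of the link energies}

We encode each $\epsilon_z$ by the binary digits of $\epsilon_z/W+1/2$, which are independent and fair (see \cite{DHS} for such encodings in first-passage percolation).

\begin{proposition}
\label{polymer}
There are energies $R(e)$, each depending only on the on-site energies in the support of $e$, with the following properties.

(i) For a $0$-link, $m|e|\le R(e)\le\rho_0$, and $R(e)$ depends only on the first $\lceil\rho_0\rceil$ digits at each site.

(ii) For a $j$-link with $j\ge1$, $|R(e)|\le r_j$.

(iii) For every $j$-link,
\begin{equation}
\|\sigma(e)-\tau(e)\|_p\le\ell_j^{1/3+3\delta},\qquad
\P\big(|\sigma(e)-\tau(e)|>\ell_j^\delta\big)\le\ell_j^{-30d}.
\label{approx}
\end{equation}
\end{proposition}

\pf Let $e$ be a $0$-link with support $Q$. Resample all digits beyond the first $\lceil\rho_0\rceil$, and denote the new quantities by primes. Then $G_Q-G_Q'=G_Q(H_Q-H_Q')G_Q'$, and the on-site energies differ by at most $W2^{-\rho_0}$. Outside a negligible event, all entries of $G_Q$ and $G'_Q$ have modulus at most $e^{\ell_0^\delta}$, and $\tau(e)\le\ell_0^\delta(1+\ell_0)$. Since $\rho_0\gg\ell_0^{1+\delta}$, we then have $|\tau(e)-\tau'(e)|\le1$. Hence $\tau(e)\approx\tau'(e)$.

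By Jensen's inequality, the conditional expectation $\hat\tau(e)$ of $\tau(e)$ given the retained digits satisfies $\hat\tau(e)\approx\tau(e)$. Let $R(e)$ be the point of $[m|e|,\rho_0]$ closest to $\hat\tau(e)$. Lemmas \ref{tri} and \ref{local} give $m|e|\lesssim\tau(e)\lesssim\rho_0$, so $R(e)\approx\tau(e)$. This implies Eq.~\ref{approx} for $j=0$.

Now assume Eq.~\ref{approx} at level $j$. For a $(j+1)$-link $e$, put $Y(e)=\tau(e)-\min\sum_a\sigma(e_a)$. Use Eq.~\ref{minplus}, and apply Lemma \ref{sparse} to $Z=(|\sigma-\tau|-\ell_j^\delta)_+$. This gives
\begin{equation}
\|Y(e)\|_p\le C\ell_j^{1/2+3\delta}+\ell_j^{1/3+O(\delta)}\le\ell_{j+1}^{1/3+3\delta}.
\end{equation}
Let $R(e)$ be the point of $[-r_{j+1},r_{j+1}]$ closest to $Y(e)$. By Eq.~\ref{dp}, $|\sigma(e)-\tau(e)|=(|Y(e)|-r_{j+1})_+$. This is at most $|Y(e)|$, and it is nonzero with probability at most $\ell_{j+1}^{-\delta p}=\ell_{j+1}^{-30d}$. \eop

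Let $\gamma(e)$ be the optimal tree obtained from Eq.~\ref{dp}, with ties broken by a fixed ordering of the chains. It depends only on the on-site energies in the support of $e$. For the $J$-link $(x,y)$, we write $\gamma_*$ for this tree and $g$ for its energy. We have shown
\begin{equation}
\|T(x,y)-g\|_2\le Cn^{1/3+3\delta}.
\label{Tg}
\end{equation}

\subsection{Self-overlap of the ground state}

Different branches of a tree can visit the same region, which increases the sensitivity to the disorder there. For $B\in\B_j$, let $N_B(\gamma)$ be the number of $j$-links of $\gamma$ whose support meets $B$. Set
\begin{equation}
\langle\gamma,\gamma'\rangle=\sum_{j=0}^J\ell_j^{5/6}\sum_{B\in\B_j}N_B(\gamma)N_B(\gamma'),\qquad\Phi(\gamma)=\langle\gamma,\gamma\rangle .
\end{equation}

Consider any tree $\gamma$ rooted at level $k$, and a level $i\le k$. We use the nesting of supports and the bound $\prod_{j<k}\ell_j\le\ell_k^2$. Multiplying the bounds for single chains over the levels $i,\dots,k-1$ gives two counts.

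(C1) At most $\ell_k^{6d\delta}$ of the $i$-links of $\gamma$ have a support meeting a given box of radius $3\rho_i$.

(C2) The number $|\gamma|_i$ of $i$-links is at most $\ell_k^{1+4\delta}/\ell_i$.

Each support of level $i$ meets at most $\ell_i^{3d\delta}$ blocks of $\B_i$. Hence
\begin{equation}
\ell_i^{5/6}\sum_{B\in\B_i}N_B(\gamma)^2\le\ell_k^{1+O(\delta)}\ell_i^{-1/6},\qquad\Phi(\gamma)\le\ell_k^{1+O(\delta)} .
\label{crude}
\end{equation}
For the ground state, the loss $O(\delta)$ in the exponent can be removed.

\begin{proposition}
\label{overlap}
For large $n$, $\E\,\Phi(\gamma_*)\le n$.
\end{proposition}

\pf {\it Step 1: branches overlap only near their junctions.} Let $e$ be a $k$-link with $k\ge2$, and put $\ell=\ell_k$, $\lambda=\ell^\delta$. Then $\ell_{k-1}=\ell^{2/3}$ and $\ell_{k-2}=\ell^{4/9}$. With $e_i$ the children of $e$ in $\gamma(e)$, define $X(e)=\Phi(\gamma(e))-\sum_i\Phi(\gamma(e_i))$. We claim that
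\begin{equation}
\P\big(X(e)>\tfrac12\ell^{9/10}\big)\le\ell^{-9d}.
\label{X}
\end{equation}

List the $(k-2)$-links of $\gamma(e)$ in order as $f_c=(z_c,z_{c+1})$. There are at most $\ell^{5/9+O(\delta)}$ of them. By Eq.~\ref{crude}, the levels $k$ and $k-1$ contribute at most $\ell^{8/9+O(\delta)}$ to $X(e)$. The other levels contribute $2\sum\langle\gamma(f_a),\gamma(f_b)\rangle$, summed over the pairs $a<b$ with different parents. Each term is at most $\ell^{4/9+O(\delta)}$, and it vanishes unless $|z_a-z_b|\le3\rho_{k-2}$. It remains to count these close pairs.

We work on the event where the following hold:

(a) Eq.~\ref{good} is valid for all points of the support of $e$, and $|\sigma(e)-T(e)|\le2\lambda$;

(b) every $(k-2)$-link $f$ starting in this support satisfies $|\sigma(f)-T(f)|\le2\lambda$ and $T(f)\ge m|f|-\lambda$.

There are at most $\ell^{2d}$ such links $f$. By Eq.~\ref{approx} and Lemmas \ref{tri} and \ref{local}, the event fails with probability at most $C\ell^{2d-40d/3}\le\ell^{-9d}$.

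The energies $R$ of $e$ and of its children sum to at most $r_k+\ell^{1/3+O(\delta)}r_{k-1}\le\ell^{5/9+O(\delta)}$ in modulus. On our event, therefore,
\begin{equation}
\sum_cT(f_c)\le T(e)+\ell^{5/9+O(\delta)}.
\end{equation}
For a close pair, bound $T(e)$ by the triangle inequality along the sequence that jumps directly from $z_a$ to $z_b$. Since $T(z_a,z_b)\le\ell^{4/9+O(\delta)}$, we obtain $\sum_{a\le c<b}T(f_c)\le\ell^{5/9+O(\delta)}$. Consequently
\begin{equation}
\sum_{a\le c<b}|f_c|\le\ell^{5/9+O(\delta)} .
\end{equation}

This sum includes $f_a$ and all later links of the same chain. Two consecutive links of that chain have total length more than $\ell^{4/9}$. So $f_a$ is among the last $\ell^{1/9+O(\delta)}$ links of its chain. There are at most $\ell^{1/3+O(\delta)}$ chains, and by (C1) each $f_a$ has at most $\ell^{O(\delta)}$ close partners. There are thus at most $\ell^{4/9+O(\delta)}$ close pairs, and $X(e)\le\ell^{8/9+O(\delta)}$. This proves Eq.~\ref{X}.

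{\it Step 2: comparison with a linear functional.} Put $\Psi(\gamma)=\sum_j\ell_j^{9/10}|\gamma|_j$ and $Z(e)=[\Phi(\gamma(e))-\Psi(\gamma(e))]_+$. For a $k$-link, $Z(e)\le\ell_k^{1+O(\delta)}$. We show by induction that $\P(Z(e)>0)\le\ell_k^{-8d}$.

For $k=0,1$, Eq.~\ref{crude} gives $\Phi\le\ell_k^{8/9+O(\delta)}\le\Psi$, so $Z(e)=0$. For $k\ge2$, the event $Z(e)>0$ requires $X(e)+\sum_iZ(e_i)>\ell_k^{9/10}$. By Lemma \ref{sparse} and the induction hypothesis, $\|\sum_iZ(e_i)\|_p\le\ell_k^{2/3+O(\delta)}$. This sum therefore exceeds $\frac12\ell_k^{9/10}$ with probability at most $\ell_k^{-p/5}$. Together with Eq.~\ref{X}, this closes the induction. In particular $\E\Phi(\gamma_*)\le\E\Psi(\gamma_*)+1$.

{\it Step 3: length of the ground state.} Let $\len$ be the total length of the $0$-links of $\gamma_*$. At every level, the links have total length at most $\len$. An $\ell_j$-chain with $k$ steps has length at least $(k-1)\ell_j/2$. Hence $|\gamma_*|_j\le|\gamma_*|_{j+1}+2\len/\ell_j$, and so $|\gamma_*|_j\le1+3\len/\ell_j$. Proposition \ref{polymer} then gives
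\begin{equation}
g\ge m\len-\sum_{j\ge1}r_j|\gamma_*|_j\ge\frac m2\len-2r_J .
\end{equation}
By Eq.~\ref{Tg} and Lemma \ref{tri}(iv), $\E g\le Cn$, so $\E\len\le Cn$. Finally $\E\Psi(\gamma_*)\le2n^{9/10}+Cn\ell_0^{-1/10}\le n-1$. \eop

\section{Statistics of renormalized hoppings at large distance}
\label{secstat}

\subsection{Local elimination of the large-scale energies}

The argument of \cite{BKS} cannot be applied directly to $g$, because a single digit can change the link energies at every level. We therefore remove these energies near one block at a time, from the largest scale downwards. At each step we add a non-random repulsion, which prevents the ground state from crowding into that block.

Put $\B_{J+1}=\{\T\}$, and let $B^+\in\B_{j+1}$ be the block containing $B\in\B_j$. For $B\in\B_j$ with $j\le J$, define
\begin{equation}
\|\gamma\|_B^2=\sum_{i\le j}\ \ell_i^{5/6}\sum_{B'\in\B_i,\ B'\subset B}N_{B'}(\gamma)^2 ,
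\end{equation}
and put $\|\gamma\|_\T^2=\Phi(\gamma)$. Starting from $\En_\T=\En$, set for $B\in\B_j$ and $J\ge j\ge1$
\begin{equation}
\En_B(\gamma)=\En_{B^+}(\gamma)-U_B(\gamma)+\theta_j\|\gamma\|_B,\qquad\theta_j=\ell_j^{-1/15}.
\end{equation}
Here $U_B(\gamma)$ is the sum of $R(f)$ over the $j$-links $f$ of $\gamma$ whose support meets $B$. Let $g_B$ be the minimum of $\En_B$ over the trees rooted at $(x,y)$. Let $\gamma_B$ be the first minimizer in a fixed ordering, with $\gamma_\T=\gamma_*$ and $g_\T=g$.

\begin{lemma}
\label{penal}
For $0\le j<k\le J+1$ and $D\in\B_k$,
\begin{equation}
\sum_{B\in\B_j,\ B\subset D}\|\gamma_{B^+}\|_B^2\le2\,\|\gamma_D\|_D^2 .
\label{mass}
\end{equation}
For $1\le j\le J$,
\begin{equation}
\sum_{B\in\B_j}\|g_B-g_{B^+}\|_2^2\le8\,\theta_j^2\,n .
\label{cost}
\end{equation}
\end{lemma}

\pf Let $B\in\B_j$ with $1\le j\le J$. One has $|U_B(\gamma)|\le r_jN_B(\gamma)\le\eta_j\theta_j\|\gamma\|_B$, where $\eta_j=\ell_j^{-1/60+4\delta}$. Evaluating $\En_B-\En_{B^+}$ on the two minimizers gives
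\begin{equation}
(1-\eta_j)\,\theta_j\|\gamma_B\|_B\ \le\ g_B-g_{B^+}\ \le\ (1+\eta_j)\,\theta_j\|\gamma_{B^+}\|_B .
\label{sandwich}
\end{equation}
In particular $\|\gamma_B\|_B\le\frac{1+\eta_j}{1-\eta_j}\|\gamma_{B^+}\|_B$. Also, for any tree $\gamma$ and any block $P$, the sum of $\|\gamma\|_B^2$ over the blocks with $B^+=P$ is at most $\|\gamma\|_P^2$. Apply these two inequalities alternately from level $j$ up to level $k$. Since $\prod_j\big(\frac{1+\eta_j}{1-\eta_j}\big)^2\le2$ for large $n$, we obtain Eq.~\ref{mass}.

Eq.~\ref{cost} follows from Eq.~\ref{sandwich}, Eq.~\ref{mass} with $D=\T$, and Proposition \ref{overlap}. \eop

\subsection{Variance}

We now adapt the hypercontractive estimate of Talagrand \cite{Talagrand} and the averaging over translations of \cite{BKS}.

\subsubsection{Share of the variance carried by each site}

Expand a square-integrable function of the digits in the Walsh basis, $F=\sum_A\hat F(A)\chi_A$, where $A$ runs over the finite sets of digits. With $I_z$ the set of digits of site $z$, define the seminorms
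\begin{equation}
\alpha_z(F)^2=\sum_{A\ne\emptyset}\frac{|A\cap I_z|}{|A|}\hat F(A)^2,\qquad\text{so that}\qquad\sum_z\alpha_z(F)^2=\Var F .
\label{share}
\end{equation}
Let $B_j(z)$ be the block of $\B_j$ containing $z$. Put $F=T(x,y)$ and $\beta_z=\alpha_z(g_{B_1(z)})$. The triangle inequality gives $\alpha_z(F)\le\beta_z+\beta'_z$, where
\begin{equation}
\beta'_z=\alpha_z(F-g)+\sum_{j=1}^J\alpha_z\big(g_{B_j(z)}-g_{B_{j+1}(z)}\big).
\end{equation}
For each block $B$, Eq.~\ref{share} gives $\sum_{z\in B}\alpha_z(g_B-g_{B^+})^2\le\|g_B-g_{B^+}\|_2^2$. Write $|\cdot|_2$ for the Euclidean norm over the sites $z$. By Eqs.~\ref{Tg} and \ref{cost},
\begin{equation}
|\beta'|_2\le Cn^{1/3+3\delta}+\sqrt{8n}\sum_{j\ge1}\theta_j\le C\sqrt n\,\ell_0^{-1/10}.
\label{err}
\end{equation}

\subsubsection{Influence of one digit}

Let $z\in B\in\B_0$ and $i\in I_z$. Let $\partial_i=\sum_{A\ni i}\hat g_{B^+}(A)\chi_A$, which is half the difference between $g_{B^+}$ and its value after flipping digit $i$. All energies of level $j\ge1$ that depend on this digit have been removed from $\En_{B^+}$. Hence $\partial_i=0$ unless $i$ is among the first $\lceil\rho_0\rceil$ digits of $z$. In that case the flip changes $\En_{B^+}(\gamma)$ by at most $\rho_0N_B(\gamma)$, so it raises $g_{B^+}$ by at most $\rho_0N_B(\gamma_{B^+})$. The flip is a measure-preserving involution, and therefore
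\begin{equation}
\|\partial_i\|_2^2\le\rho_0^2\,\nu_B,\qquad\P(\partial_i\ne0)\le2\nu_B,\qquad\text{where }\ \nu_B=\E\,N_B(\gamma_{B^+})^2 .
\end{equation}
Eq.~\ref{mass} and Proposition \ref{overlap} give $\sum_B\nu_B\le2n\ell_0^{-5/6}$. With Eq.~\ref{l0}, the sum over all digits of all sites satisfies
\begin{equation}
|\beta|_2^2\le\sum_i\|\partial_i\|_2^2\le\ell_0^d\lceil\rho_0\rceil\rho_0^2\sum_B\nu_B\le\ell_0^{d+3}n\le n(\ln n)^{3/4}.
\label{total}
\end{equation}

Put $h=\ell_{J-2}=n^{4/9}$. Call $B\in\B_0$ and its sites {\it light} if $\nu_B\le h^{-1/2}$, and {\it heavy} otherwise. Split $\beta=\beta^{\rm light}+\beta^{\rm heavy}$ accordingly.

\subsubsection{Light sites}

The Bonami--Beckner inequality \cite{Bonami} states that $\sum_A2^{-|A|}\hat v(A)^2\le\|v\|_{3/2}^2$ for any function $v$ of the digits. H\"older's inequality gives $\|v\|_{3/2}^2\le\|v\|_2^2\,\P(v\ne0)^{1/3}$. Separating the sets with $|A|>M$ from those with $|A|\le M$, we obtain
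\begin{equation}
\sum_{A\ni i}\frac{\hat g_{B^+}(A)^2}{|A|}\le\|\partial_i\|_2^2\Big(\frac1M+2^M(2\nu_B)^{1/3}\Big).
\end{equation}
Choose $2^M=n^{1/27}$. In a light block $\nu_B^{1/3}\le n^{-2/27}$, so the bracket is at most $C/\ln n$. Summing over the digits of the light sites and using Eq.~\ref{total} gives
\begin{equation}
|\beta^{\rm light}|_2^2\le Cn(\ln n)^{-1/4}.
\label{light}
\end{equation}

\subsubsection{Heavy sites}

Let $D\in\B_{J-2}$. Only the subtrees rooted at $(J-2)$-links whose support meets $D$ contribute to $\|\gamma\|_D$. By (C1) and Eq.~\ref{crude}, every tree therefore satisfies $\|\gamma\|_D^2\le hn^{O(\delta)}$. Eq.~\ref{mass} then gives $\sum_{B\subset D}\nu_B\le hn^{O(\delta)}$. A box of radius $h$ meets at most $C$ blocks $D$, and $\ell_0^d\le n^\delta$. Such a box thus contains at most $h^{3/2}n^{O(\delta)}$ heavy sites.

Let $\mathcal M$ be the operator that averages a function of $z$ over $Q(z,h)$. It is a contraction for $|\cdot|_2$. Cauchy--Schwarz in each box gives
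\begin{equation}
|\mathcal M\beta^{\rm heavy}|_2^2\le h^{3/2-d}\,n^{O(\delta)}\,|\beta|_2^2\le n^{7/9+O(\delta)} .
\label{heavy}
\end{equation}
The last step uses $d\ge2$.

\subsubsection{Averaging over translations}

Let $\bar F$ be the average of $T(x+t,y+t)$ over $t\in Q(0,h)$. Lemma \ref{tri} gives $\|F-\bar F\|_2\le Ch$. By translation invariance, $\alpha_z(T(x+t,y+t))=\alpha_{z-t}(F)$. Hence $\alpha_z(\bar F)\le[\mathcal M(\beta+\beta')]_z$, and
\begin{equation}
\sqrt{\Var F}\le Ch+|\beta'|_2+|\beta^{\rm light}|_2+|\mathcal M\beta^{\rm heavy}|_2 .
\end{equation}
Insert Eqs.~\ref{err}, \ref{light} and \ref{heavy}, and note that $\ell_0^{-1/5}\le(\ln n)^{-\kappa}$. We obtain $\Var T(x,y)\le Cn/(\ln n)^\kappa$ for large $n$. Bounded $n$ is covered by Lemma \ref{tri}(iv). With Lemma \ref{VG}, this proves Eq.~\ref{var}.

\subsection{Localization length}

For $w\in\Z^d$, let $\varphi(w)=\E\,T_{Q(0,\rho)}(0,w)$ with $\rho=(1+|w|)^{1+2\delta}$. By Lemma \ref{local}, $|\E T(u,u+w)-\varphi(w)|\le C$ on every torus with $L\ge4\rho$. Applying Lemmas \ref{tri} and \ref{local} on a large enough torus gives
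\begin{equation}
\varphi(w+w')\le\varphi(w)+\varphi(w')+C,\qquad m|w|-C\le\varphi(w)\le C(1+|w|).
\end{equation}
By Fekete's lemma, $\mu(w)=\lim_k\varphi(kw)/k$ exists and $\varphi(w)\ge\mu(w)-C$. The function $\mu$ is homogeneous, subadditive, invariant under the lattice symmetries, and at least $m|w|$. It therefore extends to a norm on $\mathbb R^d$. Since $\varphi$ is Lipschitz, approximation by finitely many rational directions gives $\varphi(w)=\mu(w)+o(|w|)$.

Return to the given torus. Denote by $\mu_L$ the minimum in Eq.~\ref{mean}, and put $\ell=n^{1-3\delta}$. The comparison of $\E T$ with $\varphi$ applies to all steps of length at most $\ell$.

For the upper bound, cut the minimizing vector $y-x+Lk$ into $O(n/\ell)$ nearly equal lattice vectors, of lengths between $\ell/3$ and $\ell$. Lemma \ref{tri}(i) gives $\E T(x,y)\le\mu_L+o(n)$.

For the lower bound, put $c=1/(10d)$ and choose a net of mesh $n^{1-c}$ in $Q(x,n^{1+2\delta})$. It has at most $n^{1/5+O(\delta)}$ pairs of points, and for each pair $\Var T\le Cn^{1+2\delta}$. By Chebyshev's inequality, with probability at least $1-n^{-2/15+O(\delta)}$, all these pairs satisfy $|T-\E T|\le n^{2/3}$. Lemma \ref{tri} allows us to move arbitrary endpoints to the net. Thus, with probability tending to one,
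\begin{equation}
|T(u,v)-\E T(u,v)|\le n^{1-c+O(\delta)}\qquad\text{for all }u,v\in Q(x,n^{1+2\delta}).
\end{equation}
Take a realization for which this holds and for which the chain of Eq.~\ref{geod} exists. That chain has at most $n^{5\delta}$ steps, so it stays in the box. Regard its steps as vectors $w_a\in\Z^d$ with $|w_a|\le\ell$. Their sum belongs to $y-x+L\Z^d$. Hence
\begin{equation}
\E T(x,y)\ge\sum_a\varphi(w_a)-n^{1-c+O(\delta)}\ge\sum_a\mu(w_a)-o(n)\ge\mu_L-o(n).
\end{equation}
With Lemma \ref{VG}, this proves Eq.~\ref{mean} and completes the proof of Theorem \ref{main}. \eop

\subsection{Consequences}

(i) Consider the hopping $V_L$ of \cite{MG}, between two surviving sites at distance $n=L/2$ along an axis. Define $\xi_{loc}=1/\mu(1,0,\dots,0)$. Convexity and reflection symmetry give $\mu(w)\ge|w_1|/\xi_{loc}$, so $\mu_L=n/\xi_{loc}$. Therefore, in mean square,
\begin{equation}
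\frac{\ln|V_L|}{n}\to-\frac1{\xi_{loc}},\qquad\frac{\ln|V_L|-\E\ln|V_L|}{\sqrt n}\to0 .
\end{equation}
For no non-random centering $a_L$ does $(\ln|V_L|-a_L)/\sqrt n$ have a non-degenerate limit law, Gaussian or otherwise.

(ii) For $S=\{x,y\}$ and $E=0$, the two-point Landauer transmission computed in \cite{MG} can be written
\begin{equation}
\mathcal T=\frac{4V_{xy}^2}{|\Delta|^2},\qquad\Delta=(\epsilon^R_x+i)(\epsilon^R_y+i)-V_{xy}^2 .
\end{equation}
One has $|\Delta|\ge1-V_{xy}^2$, and $|\Delta|\ge2|V_{xy}|$ because $\mathcal T\le1$. Thus $|\Delta|\ge3/4$. Eq.~\ref{defV} and Lemma \ref{tri}(ii) give $\ln|\Delta|\lesssim0$. Hence $\ln\mathcal T\approx2\ln|V_{xy}|$, and Theorem \ref{main} applies to $\frac12\ln\mathcal T$. In particular, the ratio $\Var(\ln\mathcal T)/|\E\ln\mathcal T|$ tends to zero at large distance, whereas it has a positive limit in one dimension.

\section{Conclusion}
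\label{secconc}

We have studied the renormalized hoppings of the Anderson model in dimension $d\ge2$ under the localization condition of Eq.~\ref{loc}, which holds at every energy when $W>32d^2$. Three statements have been proved:

(a) up to an error of order $n^{1/3+3\delta}$, the quantity $-\ln|V|$ is the ground-state energy of a polymer whose local energies include all interferences and resonances;

(b) its leading behavior is given by a deterministic norm, so the typical localization length exists in every direction;

(c) its variance is at most $Cn/(\ln n)^\kappa$, which excludes the one-dimensional log-normal law, both for the hoppings and for the two-point transmission at the band center.

Several features of the numerical picture of \cite{MG} remain unproved. We have not shown that $\omega<1/2$, nor identified the limit law, nor treated the critical point. The exponent $\kappa$ has not been optimized. The value $W=40$ simulated in \cite{MG} lies below our explicit threshold, so there the theorem is conditional on Eq.~\ref{loc}.

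\end{document}
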